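\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\Her}{\operatorname{Her}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\K}{\mathcal K}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CT}{\mathcal T}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}

\title[Locally finite nuclear dimension]{Nuclear $C^*$-algebras without
locally finite nuclear dimension}
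\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L05, 46L35, 46L85}

\begin{document}
\begin{abstract}
We show that the group $C^*$-algebra of $\Z\wr\Z$ cannot be locally
approximated by subalgebras of finite nuclear dimension. We also prove
that a simple $C^*$-algebra which admits such approximations is stably
finite or purely infinite. Hence nuclearity does not imply locally finite
nuclear dimension, even for separable, unital, simple $C^*$-algebras
satisfying the UCT.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}

By Connes' theorem, an injective von Neumann algebra can be approximated
from within by finite-dimensional subalgebras. An analogous statement for
nuclear $C^*$-algebras needs a much larger supply of building blocks. A
natural candidate is the class of algebras of finite nuclear dimension,
introduced by Winter and Zacharias \cite{WZ}.

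A $C^*$-algebra $A$ has \emph{locally finite nuclear dimension} if, for
every finite set $F\subset A$ and every $\varepsilon>0$, some
$C^*$-subalgebra $B\subseteq A$ of finite nuclear dimension satisfies
$\operatorname{dist}(x,B)<\varepsilon$ for all $x\in F$. No bound is
imposed on the dimensions of the subalgebras. Winter introduced this
property as a hypothesis of his $\mathcal Z$-stability theorem
\cite{Winter}, and it remains in use in the regularity theory of
$C^*$-algebras; see \cite{Thiel} for a recent instance and \cite{STW} for
a survey of the area. It implies nuclearity. To our knowledge, the converse
has been open since the property was introduced.

\begin{question}
Does every separable nuclear $C^*$-algebra have locally finite nuclear
dimension? Is this true at least for simple algebras?
\end{question}

The answer is affirmative for approximately subhomogeneous algebras
\cite{NW}. This includes Villadsen's algebras \cite{Villadsen}, whose own
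nuclear dimension is infinite. It is also affirmative for separable,
unital, simple, nuclear, $\mathcal Z$-stable algebras, whose nuclear
dimension is at most one \cite{CETWW}. The known ways of proving that the
nuclear dimension is infinite do not settle the question. They exclude each
value of the dimension by means of a different finite set, whereas a
counterexample needs a single finite set that excludes all values, even
after a small perturbation.

Our first result gives such a counterexample among the $C^*$-algebras of
finitely generated metabelian groups.

\begin{maintheorem}\label{mainA}
The group $C^*$-algebra $C^*(\Z\wr\Z)$ does not have locally finite nuclear
dimension.
\end{maintheorem}

This algebra is the crossed product of $C(\T^{\Z})$ by the shift. It is
nuclear and residually finite-dimensional, and it has a faithful trace.
That its nuclear dimension is infinite follows from the work of Giol and
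Kerr \cite{GK}. Theorem~\ref{mainA} says that the same holds for every
subalgebra that comes sufficiently close to the two standard generators.
It also shows that locally finite nuclear dimension is not preserved by
crossed products by $\Z$.

Our second result answers the question for simple algebras.

\begin{maintheorem}\label{mainB}
Let $A$ be a $C^*$-algebra with locally finite nuclear dimension.
\begin{enumerate}
\item If $A$ is unital and has no tracial state, then
$1\oplus1\precsim a$ for every full $a\in A_+$.
\item If $A$ is simple, then $A$ is stably finite or purely infinite.
\end{enumerate}
Consequently, there is a separable, unital, simple, nuclear $C^*$-algebra
in the UCT class which does not have locally finite nuclear dimension. It
can be chosen so that its stabilization has no nonzero finite projection.
\end{maintheorem}

For finite nuclear dimension, the dichotomy in (2) is due to Winter and
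Zacharias \cite[Theorem~5.4]{WZ}. The difficulty in the local case is that
the approximating subalgebras need not be simple. Finite nuclear dimension
implies weak pure infiniteness when there are no nontrivial lower
semicontinuous traces at all \cite[Section~5]{WZ}, and then pure
infiniteness by the recent preprint \cite{OAweak}. An approximating
subalgebra, however, inherits only the absence of tracial states. It may
have elementary subquotients, and its ideals may carry many traces. The
question remains open for simple stably finite algebras.

The proof of Theorem~\ref{mainA} shares an ingredient with the work of
Ma and Zheng \cite{MZ}. Building on a
construction of Suzuki, they use an endomorphism $\delta$ and a projection
$q$ such that $q\oplus q$ is infinite, while sums of distinct iterates
$\delta^k(q)$ are finite. They build $\delta$ into the algebra as the
monodromy of a mapping torus. A single unwanted projection is then forced
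to recur along the whole forward orbit of $q$, which is impossible
\cite[Lemma~5.1]{MZ}. We build $\delta$ into the algebra by means of an
isometry. The whole forward orbit is then encoded by finitely many
elements, subject to relations which survive small perturbations, and it
can be played against Robert's comparison theorem \cite{Robert} in every
approximating subalgebra. The Euler class obstruction behind this argument
is that of Villadsen and R\o rdam \cite{Villadsen,Rordam}.

In Theorem~\ref{mainB} no orbit is given, and the orthogonal full elements
which replace the iterates have to be constructed. Robert and Tikuisis
found such elements in algebras of finite nuclear dimension without simple
purely infinite quotients \cite[Section~3]{RT}, a hypothesis that fails
here. We combine their method for producing central sequences
\cite[Section~4]{RT} with the law of large numbers for product states, as
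used for mean-field observables. The link between characters of central
sequence algebras, tensor powers and orthogonal full elements is due to
Kirchberg and R\o rdam \cite{KR}, and their character criterion for
$\mathcal Z$-stability was recently proved in \cite{OAchar}. That criterion
does not apply to our subalgebras, which need not be $\mathcal Z$-stable,
and our proofs use neither \cite{OAchar} nor \cite{OAweak}.

\subsection*{Outline of the paper}
Section~\ref{sec:preliminaries} collects the facts on nuclear dimension and
two perturbation lemmas. Section~\ref{sec:toeplitz} constructs a Toeplitz
algebra that obstructs local approximation and locates it in a quotient of
$C^*(\Z\wr\Z)$. Section~\ref{sec:central} produces central sequences of
almost square-zero elements. Section~\ref{sec:full} turns them into
orthogonal full elements and ends with the proofs of Theorems~\ref{mainA}
and~\ref{mainB}.

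\section{Preliminaries}\label{sec:preliminaries}

We write $\N=\{0,1,2,\ldots\}$, $\K=\K(\ell^2(\N))$ and
$\Her(a)=\overline{aBa}$ for $a\in B_+$. Ideals are closed and two-sided,
and nonzero representations of unital algebras are taken to be unital. If
$B$ is unital, then $a\in B_+$ is full if and only if no nonzero
representation annihilates it, if and only if $\sum_jr_j^*ar_j=1$ for
finitely many $r_j\in B$. The symbol $\precsim$ denotes Cuntz
subequivalence, and $[a]$ is the class of $a$ in the Cuntz semigroup
$\Cu(B)$. A simple algebra is stably finite if its stabilization has no
infinite projection. An algebra is liminal if it acts by compact operators
in every irreducible representation. This property passes to subalgebras
and quotients.

A $C^*$-algebra $B$ satisfies $\dn B\le n$ if its identity map is a
point-norm limit of maps $\sum_{i=0}^n\varphi_i\psi_i$, where each $F_i$ is
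a finite-dimensional algebra, $\psi_i:B\to F_i$ is a completely positive
contraction, and $\varphi_i:F_i\to B$ is a completely positive contraction
of order zero. By \cite[Proposition~3.2]{WZ}, the approximations can be
chosen so that
\begin{equation}\label{almostzero}
 \|\psi_i(a)\psi_i(b)\|\longrightarrow0
 \qquad(a,b\in B_+,\ ab=0).
\end{equation}
The condition $\dn\le n$ passes to quotients, hereditary subalgebras,
matrix algebras, unitizations and finite direct sums. If $\dn B\le n$,
every finite subset of $B$ lies in a separable subalgebra with $\dn\le n$.
See \cite[Section~2]{WZ} for these facts.

Let $\varphi:M_r\to B$ be a completely positive contraction of order zero,
and put $d=\varphi(e_{11})$. The structure theorem for such maps
\cite{WZzero} gives an identification
\begin{equation}\label{block}
 \Her(\varphi(1))=\Her(d)\otimes M_r,\qquad
 \varphi(w)=d\otimes w,\qquad y=y\otimes e_{11}
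\end{equation}
for $w\in M_r$ and $y\in\Her(d)$. Every representation $\rho$ of $B$
satisfies
\begin{equation}\label{blocknorm}
 \|\rho(y\otimes w)\|=\|\rho(y)\|\,\|w\|.
\end{equation}
For an order zero map on a direct sum of matrix algebras, the hereditary
subalgebras belonging to different summands are orthogonal.

\begin{theorem}[Robert \cite{Robert}]\label{robert}
Suppose that $\dn B\le n$.
\begin{enumerate}
\item Let $x,y_0,\ldots,y_n\in\Cu(B)$. If for each $j$ there is $k\ge1$
with $(k+1)x\le ky_j$, then $x\le y_0+\cdots+y_n$.
\item If $B$ is $\sigma$-unital and has neither a nonzero unital quotient
nor a nonzero bounded trace, then $B$ is stable.
\end{enumerate}
\end{theorem}

In \cite{Robert}, the second assertion is deduced from the first by means
of results of Ortega, Perera and R\o rdam.

\begin{lemma}\label{permanence}
Locally finite nuclear dimension passes from $A$ to its quotients, to
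$M_k(A)$, and to $pAp$ for every projection $p\in A$.
\end{lemma}
\begin{proof}
For the first two assertions, take the images and the matrix amplifications
of the approximating subalgebras. For the third, let $F\subset pAp$ be
finite, and let $B\subseteq A$ be a subalgebra of finite nuclear dimension
that approximates $F\cup\{p\}$ closely. Then $B$ contains a projection $p'$
close to $p$, and $up'u^*=p$ for a unitary $u$ close to $1$ in the
unitization of $A$. The subalgebra $up'Bp'u^*$ of $pAp$ has finite nuclear
dimension and approximates $F$ closely.
\end{proof}

\begin{lemma}\label{perturb}
Let $A$ be unital with locally finite nuclear dimension. Let $a\in A_+$ be
full, and let $v\in M_{r,m}(A)$ satisfy $v^*v=1_m$. Then there are a
separable subalgebra $B\subseteq A$ of finite nuclear dimension containing
$1_A$, an element $b\in B_+$ that is full in $B$, and $w\in M_{r,m}(B)$
such that
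\[
 b\precsim a\text{ in }A,\qquad w^*w=1_m,\qquad\|v-w\|<1/2.
\]
\end{lemma}
\begin{proof}
Write $\sum_jr_j^*ar_j=1$ and choose $\varepsilon>0$ with
$\|1-\sum_jr_j^*(a-\varepsilon)_+r_j\|<1/2$. Let $B$ be a subalgebra of
finite nuclear dimension that approximates $a^{1/2}$, the $r_j$ and the
entries of $v$. By the permanence properties above, we may assume that $B$
is separable and contains $1_A$. If the approximation is close enough,
there are $a_0\in B_+$ and $r_j'\in B$ with
\[
 \|a-a_0\|<\varepsilon,\qquad
 \Bigl\|1-\sum_jr_j'^*(a_0-\varepsilon)_+r_j'\Bigr\|<1.
\]
Then $b=(a_0-\varepsilon)_+$ is full in $B$ and $b\precsim a$. Finally,
take $w=v_0(v_0^*v_0)^{-1/2}$ with $v_0\in M_{r,m}(B)$ sufficiently close
to $v$.
\end{proof}

\section{Construction of the Toeplitz algebra}\label{sec:toeplitz}

In this section, we encode all the iterates of a projection under an
endomorphism in a finite set, and show that this set obstructs local
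approximation.

Let $X=(S^2)^{\N}$ and define a unital endomorphism of $C(X)$ by
\[
 \delta(f)(x_0,x_1,\ldots)=f(x_1,x_2,\ldots).
\]
We use the same letter for its matrix amplifications. Let
$p\in M_2(C(S^2))$ be the Bott projection and define $q\in M_2(C(X))$ by
$q(x)=p(x_0)$. Then $q$ is full, and $\delta^k(q)(x)=p(x_k)$. The next
lemma is well known; compare \cite[Sections~3 and~4]{Rordam}.

\begin{lemma}\label{euler}
Let $\xi_k:X\to\C^2$, $k\in\N$, be continuous functions with
$\delta^k(q)\xi_k=\xi_k$. Then the $\xi_k$ have a common zero.
\end{lemma}
\begin{proof}
Otherwise, by compactness, $\xi_0,\ldots,\xi_{m-1}$ have no common zero for
some $m$. Fixing the coordinates $x_k$ with $k\ge m$, we get a nowhere
vanishing section of the external direct sum of $m$ Hopf line bundles over
$(S^2)^m$. The Euler class of this bundle is the cross product of $m$
generators of $H^2(S^2;\Z)$. It is nonzero, so no such section exists.
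\end{proof}

Let $\CH=C(X,\ell^2(\N))$, a Hilbert $C(X)$-module, and let $\CL(\CH)$ be
its algebra of adjointable operators. The ideal of compact operators is
$C(X)\otimes\K$, which is liminal. Let $S\in\CL(\CH)$ be the unilateral
shift, and define a unital $*$-homomorphism $\Lambda:C(X)\to\CL(\CH)$ by
\[
 \Lambda(f)=\diag\bigl(f,\delta(f),\delta^2(f),\ldots\bigr).
\]
Then $S^*\Lambda(f)S=\Lambda(\delta(f))$. The Toeplitz algebra of $\delta$
is
\[
 \CT=C^*\bigl(\Lambda(C(X)),S\bigr)\subset\CL(\CH).
\]

\begin{proposition}\label{defect}
Let $A$ be unital with locally finite nuclear dimension. Let $s\in A$ be an
isometry such that $1-ss^*$ lies in a liminal ideal $J$ of $A$. Then
$1-ss^*\precsim a$ for every full $a\in A_+$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{perturb} to $a$ and $v=s$ to obtain $B$, $b$ and $w$. Put
$e=1-ww^*$. Since $\|ww^*-ss^*\|<1$, the projection $e$ is equivalent to
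$1-ss^*$ in $A$, and hence $e\in J$. It suffices to prove $e\precsim b$.

Let $I$ be the ideal of $B$ generated by $e$, and put $D=\overline{bIb}$.
This is a hereditary subalgebra of $B$, so it is separable and has finite
nuclear dimension. It is liminal, because $D\subseteq J$. Choose
$r_1,\ldots,r_m\in B$ with $\sum_jr_j^*br_j=1$, and put $u_j=b^{1/2}r_j$.
The column $(u_1,\ldots,u_m)^T$ is an isometry, so
\[
 \theta:I\longrightarrow M_m(D),\qquad\theta(x)=(u_jxu_k^*)_{j,k},
\]
is a $*$-homomorphism, and $\theta(e)$ is equivalent to $e$.

Let $\tau$ be a bounded trace on $D$. Then
$\tilde\tau=(\tau\otimes\operatorname{Tr})\circ\theta$ is a bounded trace
on $I$. For $x\in D_+$, the elements $u_jx^{1/2}$ belong to $D$, and thus
\[
 \tilde\tau(x)=\sum_j\tau(u_jxu_j^*)
 =\sum_j\tau(x^{1/2}u_j^*u_jx^{1/2})=\tau(x).
\]
The projections $w^kew^{*k}$, $k\in\N$, are pairwise orthogonal, and each
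is equivalent to $e$ in $I$. Boundedness forces $\tilde\tau(e)=0$. Since
$e$ generates $I$, we get $\tilde\tau=0$ and so $\tau=0$.

A nonzero unital quotient of the liminal algebra $D$ would have a
finite-dimensional irreducible representation, which would give a nonzero
bounded trace on $D$. Hence there is no such quotient, and $D$ is stable by
Theorem~\ref{robert}(2). It follows that $\theta(e)\in M_m(D)$ is
equivalent to a projection in $D\subseteq\Her(b)$. Therefore $e\precsim b$.
\end{proof}

\begin{proposition}\label{toeplitz}
No $C^*$-algebra $A$ with $\CT\subseteq A\subseteq\CL(\CH)$ has locally
finite nuclear dimension.
\end{proposition}
\begin{proof}
Suppose that $A$ does. By Lemma~\ref{permanence}, so does $M_2(A)$, which
acts on $C(X,\ell^2(\N,\C^2))$. The projection
\[
 Q=\Lambda^{(2)}(q)=\bigoplus_{k\in\N}\delta^k(q)
\]
is full in $M_2(A)$, because $q$ is full and $\Lambda$ is unital. Consider
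the isometry $s=\diag(S,1)\in M_2(A)$. Its defect $e=1-ss^*$ is the
rank-one projection onto a constant unit vector $\eta$. It lies in the
liminal ideal $M_2(A\cap(C(X)\otimes\K))$.

Proposition~\ref{defect} gives $v\in M_2(A)$ with $v^*v=e$ and $vv^*\le Q$.
The section $\xi=v\eta$ satisfies $Q\xi=\xi$ and $\|\xi(x)\|=1$ for all
$x\in X$. Its components $\xi_k$ contradict Lemma~\ref{euler}.
\end{proof}

\begin{lemma}\label{wreath}
There are a quotient $R$ of $C^*(\Z\wr\Z)$ and a projection $P\in R$ such
that $PRP$ is isomorphic to an algebra lying between $\CT$ and $\CL(\CH)$.
\end{lemma}
\begin{proof}
Choose a nondegenerate closed arc $\Gamma\subsetneq\T$, distinct points
$\alpha,\beta\in\T\setminus\Gamma$, and an embedding
$(\iota_1,\iota_2,\iota_3):S^2\to\Gamma^3$. For $j\in\Z$, define
$f_j\in C(X,\T)$ by
\[
 f_j=\alpha\quad(j<0),\qquad f_{4k}=\beta,\qquad
 f_{4k+i}(x)=\iota_i(x_k)\quad(k\in\N,\ i=1,2,3).
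\]
On $C(X,\ell^2(\Z))$, let $U$ be the bilateral shift and let
$W=\diag(f_j)_{j\in\Z}$. The unitaries
\[
 W_m=U^{-m}WU^m=\diag(f_{j+m})_{j\in\Z}
\]
commute with each other. Hence $R=C^*(U,W)$ is a quotient of
$C^*(\Z\wr\Z)$.

The point $\beta$ is isolated in the spectrum of $W$. The corresponding
spectral projection $P$ belongs to $R$, and it is the projection onto the
coordinates $4k$ with $k\in\N$. Identify its range with $\CH$ by sending
the coordinate $4k$ to $k$. Then $PRP\subseteq\CL(\CH)$ and
\[
 PU^4P=S,\qquad PW_{4m+i}P=\Lambda(f_{4m+i})
 \quad(m\in\N,\ i=1,2,3).
\]
The unitaries $f_{4m+i}$ separate the points of $X$, so they generate
$C(X)$. Thus $\CT\subseteq PRP$.
\end{proof}

\section{The central sequences}\label{sec:central}

In this section, we find a bounded number of almost central, almost
square-zero elements which no representation makes simultaneously small.
An element $y$ is square-zero if $y^2=0$. A bounded sequence $(x(k))_k$ in
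$B$ is central if $\|[x(k),b]\|\to0$ for every $b\in B$. Central sequences
form a $C^*$-subalgebra of $\ell^\infty(\N,B)$.

\begin{lemma}\label{reduce}
Suppose that $\dn H\le n$, and let $Y\subset H$ be a finite set of
square-zero contractions. There are square-zero contractions
$z_0,\ldots,z_n\in H$ such that
\[
 \|\rho(y)\|\le\frac14+\sum_{j=0}^n\|\rho(z_j)\|
\]
for every $y\in Y$ and every representation $\rho$ of $H$.
\end{lemma}
\begin{proof}
For $y\in Y$, the elements $y^*y$ and $yy^*$ are orthogonal. By
\eqref{almostzero}, there is an approximation
$(F_j,\psi_j,\varphi_j)_{j=0}^n$ such that, for all $y\in Y$ and all $j$,
\[
 \Bigl\|y-\sum_{j=0}^n\varphi_j\psi_j(y)\Bigr\|\le\frac18,\qquad
 \|\psi_j(y^*y)\psi_j(yy^*)\|\le\bigl(8(n+1)\bigr)^{-4}.
\]
Write $F_j=F_j'\oplus F_j''$, where $F_j'$ is the sum of the
one-dimensional summands. If $\chi$ is a character of $F_j$, the
Cauchy--Schwarz inequality for $\omega=\chi\psi_j$ gives
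\[
 |\omega(y)|^4\le\omega(y^*y)\,\omega(yy^*)\le\bigl(8(n+1)\bigr)^{-4}.
\]
So the component of $\psi_j(y)$ in $F_j'$ has norm at most $1/(8(n+1))$.

Let $e_j\in F_j''$ be the sum of the matrix units $e_{12}$ of its summands,
and put $z_j=\varphi_j(e_j)$. By \eqref{block}, this is a square-zero
contraction. By \eqref{blocknorm}, the restriction of $\rho\varphi_j$ to
$F_j''$ has norm $\|\rho(z_j)\|$. Hence
\[
 \|\rho(\varphi_j\psi_j(y))\|\le\frac1{8(n+1)}+\|\rho(z_j)\|,
\]
and summing over $j$ proves the lemma.
\end{proof}

\begin{lemma}\label{maximal}
Let $B$ be unital without nonzero finite-dimensional representations. Let
$M$ be a maximal ideal, and let $H\subseteq B$ be a hereditary subalgebra
not contained in $M$. Then $H$ contains a square-zero contraction $y$ with
$\|y+M\|=1$.
\end{lemma}
\begin{proof}
The algebra $B/M$ is simple, unital and infinite-dimensional, so it has no
one-dimensional hereditary subalgebra. Thus there is a self-adjoint
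$b\in H$ with $b_+,b_-\notin M$. By simplicity, $y_0=b_+rb_-\notin M$ for
some $r\in B$. Note that $y_0\in H$ and $y_0^2=0$. Take $y=y_0f(|y_0|)$,
where $f(t)=1/\max(t,\|y_0+M\|)$.
\end{proof}

\begin{proposition}\label{central}
Let $B$ be separable and unital, with $\dn B\le n$ and without nonzero
finite-dimensional representations. Put
\[
 N=2(n+1)^2,\qquad c=\frac1{48(n+1)^2}.
\]
There are central sequences of contractions $(x_i(k))_k$, $1\le i\le N$,
such that $\|x_i(k)^2\|\to0$ for each $i$, and
\[
 \max_i\|\rho(x_i(k))\|\ge3c
\]
for every $k$ and every nonzero representation $\rho$ of $B$.
\end{proposition}
\begin{proof}
Put $\gamma=1/(4(n+1))$, so that $\gamma^2=3c$. Fix $0<\eta\le\gamma/2$ and
an approximation $(F_i,\psi_i,\varphi_i)_{i=0}^n$ for which the positive
contractions $h_i=\varphi_i\psi_i(1)$ satisfy $\|1-\sum_ih_i\|\le1/2$. We
first construct $N$ elements from these data.

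Let $\beta$ run over the simple summands of $F_0,\ldots,F_n$. In the
notation of \eqref{block}, the map $\varphi_i$ has the form
$w\mapsto d_\beta\otimes w$ on a summand $\beta$ of $F_i$. Let $w_\beta$ be
the component of $\psi_i(1)$ in this summand. Then $h_i$ is the orthogonal
sum of the elements $d_\beta\otimes w_\beta$ over the summands of $F_i$.
For $m\ge1$, put
\[
 f_m(t)=(\eta-|t-m\eta|)_+,\qquad H_{\beta,m}=\Her(f_m(d_\beta)).
\]
Only finitely many of these algebras are nonzero. Each is invariant under
left and right multiplication by $d_\beta$, and $H_{\beta,m}$ is orthogonal
to $H_{\beta,m'}$ when $|m-m'|\ge2$. For every contraction
$y\in H_{\beta,m}$ and every representation $\rho$, functional calculus
gives
\begin{equation}\label{local}
 \|[y,d_\beta]\|\le2\eta,\qquad
 \|\rho(yd_\beta)\|\ge(m-1)\eta\,\|\rho(y)\|.
\end{equation}
Call the pair $(\beta,m)$ admissible if $(m-1)\eta\|w_\beta\|\ge\gamma$.

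Let $M$ be a maximal ideal of $B$. Then $\|h_i+M\|\ge2\gamma$ for some $i$.
By \eqref{blocknorm}, there is a summand $\beta$ for which
$t=\|d_\beta+M\|$ satisfies $t\|w_\beta\|\ge2\gamma$. Choose $m\ge1$ with
$f_m(t)>0$. Then $H_{\beta,m}\not\subseteq M$, and $(\beta,m)$ is
admissible because
\[
 (m-1)\eta\|w_\beta\|\ge(t-2\eta)\|w_\beta\|\ge2\gamma-2\eta\ge\gamma.
\]
Lemma~\ref{maximal} gives a square-zero contraction $y_M\in H_{\beta,m}$
with $\|y_M+M\|=1$.

No maximal ideal contains all the elements $(|y_M|-1/2)_+$. As $B$ is
unital, finitely many of them generate $B$ as an ideal. We thus have finite
sets $Y_{\beta,m}\subset H_{\beta,m}$ of square-zero contractions, indexed
by the admissible pairs, such that every nonzero representation $\rho$
satisfies $\|\rho(y)\|>1/2$ for some $y$ in their union. Since
$\dn H_{\beta,m}\le n$, Lemma~\ref{reduce} applies to each $Y_{\beta,m}$
and gives square-zero contractions $z_{\beta,m,j}\in H_{\beta,m}$,
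$0\le j\le n$. For every nonzero $\rho$, there are then an admissible pair
$(\beta,m)$ and an index $j$ with
\begin{equation}\label{detect}
 \|\rho(z_{\beta,m,j})\|\ge\gamma.
\end{equation}

For $0\le i,j\le n$ and $\epsilon\in\{0,1\}$, define
\[
 z_{i,j}^{\epsilon}=\sum z_{\beta,m,j}\otimes1,\qquad
 x_{i,j}^{\epsilon}=z_{i,j}^{\epsilon}h_i
 =\sum z_{\beta,m,j}d_\beta\otimes w_\beta.
\]
Both sums run over the admissible pairs such that $\beta$ is a summand of
$F_i$ and $m\equiv\epsilon\pmod2$. Their terms lie in pairwise orthogonal
subalgebras. Hence $z_{i,j}^\epsilon$ is a square-zero contraction, and
\eqref{local} gives
\begin{equation}\label{commute}
 \|[z_{i,j}^\epsilon,\varphi_i(w)]\|\le2\eta\|w\|\qquad(w\in F_i).
\end{equation}
In particular, $\|(x_{i,j}^\epsilon)^2\|\le2\eta$. By \eqref{blocknorm},
\eqref{local}, \eqref{detect} and admissibility, every nonzero
representation $\rho$ satisfies $\|\rho(x_{i,j}^\epsilon)\|\ge\gamma^2=3c$
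for at least one of these $N$ contractions. Applying \eqref{commute} to
$\psi_i(1)$ and $\psi_i(b)$, we also obtain
\begin{equation}\label{estimate}
 \|[x_{i,j}^\epsilon,b]\|\le4\eta\|b\|
 +\|h_ib-\varphi_i\psi_i(b)\|+\|bh_i-\varphi_i\psi_i(b)\|
 \qquad(b\in B).
\end{equation}

Now carry out this construction along a sequence of approximations
converging to the identity, with $\eta\to0$. It remains to show that the
last two terms of \eqref{estimate} tend to zero. The maps $\varphi_i\psi_i$
induce completely positive maps $\theta_i$ from $B$ into
$\ell^\infty(\N,B)/c_0(\N,B)$, whose sum is the diagonal embedding $\iota$.
Represent the target faithfully on a Hilbert space. By Arveson's
Radon--Nikodym theorem \cite[Theorem~1.4.2]{Arveson}, a completely positive
map dominated by the representation $\iota$ has the form $T\iota(\cdot)$
with $T\in\iota(B)'$. Therefore
$\theta_i(b)=\theta_i(1)\iota(b)=\iota(b)\theta_i(1)$, as required.
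\end{proof}

\section{Orthogonal full elements and the dichotomy}\label{sec:full}

In this section, we average commuting copies of the central sequences to
split a full element into orthogonal full pieces. The main theorems then
follow.

Given $N\ge1$ and $0<c<1$, put $\kappa=c^2/N^2$ and fix an integer
$L\ge(8\pi N/\kappa)^2$. To a family of contractions
$\mathbf x=(x_{l,i})_{1\le l\le L,\,1\le i\le N}$ in a unital $C^*$-algebra
we associate the self-adjoint elements
\[
 Y_i=\frac1L\sum_{l=1}^L(x_{l,i}+x_{l,i}^*),\qquad
 T=\sum_{i=1}^NY_i^2,\qquad
 h(\mathbf x)=\cos(2\pi T/\kappa).
\]

\begin{lemma}\label{average}
Suppose that each $x_{l,i}$ is square-zero and commutes with $x_{l',j}$ and
$x_{l',j}^*$ for all $l'\ne l$ and all $j$. Put
$g_l=\sum_i(|x_{l,i}|-c)_+$, and suppose that $g_1\cdots g_L\ne0$. Then the
spectrum of $h(\mathbf x)$ meets both $[1/2,1]$ and $[-1,-1/2]$.
\end{lemma}
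\begin{proof}
Choose an irreducible representation of $C^*(1,\mathbf x)$ in which
$g_1\cdots g_L$ is nonzero. Passing to it can only shrink the spectrum, so
we may assume that the family acts irreducibly on a Hilbert space. Let
$\mathcal M_l$ be the unital von Neumann algebra generated by
$x_{l,1},\ldots,x_{l,N}$. These algebras commute. The center of each
commutes with the whole family, so each is a factor.

For a factor $\mathcal M$, multiplication is injective on the algebraic
tensor product $\mathcal M\odot\mathcal M'$. By induction it is injective
on $\mathcal M_1\odot\cdots\odot\mathcal M_L$. Since the spatial norm is
the smallest $C^*$-norm, every product of states on the $\mathcal M_l$
defines a state on the $C^*$-algebra that they generate. See
\cite[Section~IV.4]{Takesaki} for these two facts.

Each $g_l$ is nonzero, so for each $l$ there is $i$ with $\|x_{l,i}\|>c$.
Hence there are an index $i_0$ and a set $E\subseteq\{1,\ldots,L\}$ with
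$|E|\ge L/N$ such that $\|x_{l,i_0}\|>c$ for $l\in E$. Put
$y_{l,i}=x_{l,i}+x_{l,i}^*$. As $x_{l,i}$ is square-zero, $y_{l,i}$ has
norm $\|x_{l,i}\|$ and its spectrum is symmetric about zero. For $l\in E$,
choose states $\omega_l^0,\omega_l^1$ on $\mathcal M_l$ with
\[
 \omega_l^0(y_{l,i_0})<-c,\qquad\omega_l^1(y_{l,i_0})>c.
\]
For $l\notin E$, let $\omega_l^0=\omega_l^1$ be any state. For
$t\in[0,1]$, define
\[
 \omega_t=\bigotimes_{l=1}^L\bigl((1-t)\omega_l^0+t\omega_l^1\bigr),\qquad
 \mu_i(t)=\omega_t(Y_i),\qquad P(t)=\sum_{i=1}^N\mu_i(t)^2.
\]
The functions $\mu_i$ are affine, and $\mu_{i_0}$ has slope at least
$2c/N$. Thus $P$ is a quadratic polynomial with leading coefficient at
least $4\kappa$, and
\[
 P(0)+P(1)-2P(1/2)\ge2\kappa.
\]
It follows that the interval $P([0,1])$ has length at least $\kappa$.

Under the product state $\omega_t$, the contractions
$y_{1,i},\ldots,y_{L,i}$ are uncorrelated. Hence
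$\omega_t((Y_i-\mu_i(t))^2)\le1/L$. In the GNS representation of
$\omega_t$, with cyclic unit vector $\xi$, we therefore have
\[
 \|(T-P(t))\xi\|\le\sum_{i=1}^N\|Y_i+\mu_i(t)\|\,\|(Y_i-\mu_i(t))\xi\|
 \le\frac{2N}{\sqrt L}\le\frac{\kappa}{4\pi}.
\]
So every point of $P([0,1])$ is within $\kappa/(4\pi)$ of the spectrum of
$T$. The function $s\mapsto\cos(2\pi s/\kappa)$ takes both values $\pm1$ on
this interval and has Lipschitz constant $2\pi/\kappa$. The spectral
mapping theorem finishes the proof.
\end{proof}

\begin{proposition}\label{split}
Let $B$ be separable and unital, with finite nuclear dimension and without
nonzero finite-dimensional representations. For every full $a\in B_+$ and
every $m\ge2$, the algebra $\Her(a)$ contains $m$ pairwise orthogonal
positive elements that are full in $B$.
\end{proposition}
\begin{proof}
It suffices to treat $m=2$, since one of the two elements can then be split
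again. Take $N$, $c$ and $x_i(k)$ from Proposition~\ref{central}, and let
$L$ be as above. The sequence
\[
 g(k)=\sum_{i=1}^N(|x_i(k)|-c)_+
\]
is central, and $2c\le\|\rho(g(k))\|\le N$ for every nonzero representation
$\rho$.

Fix $k$. The element $g'=(g(k)-c)_+$ is full, so $\sum_js_j^*g's_j=1$ for
finitely many $s_j\in B$. The elements $u_j=g'^{1/2}s_j$ satisfy
\[
 \sum_ju_j^*u_j=1,\qquad G:=\sum_ju_j^*g(k)u_j\ge c1.
\]
For $z\in B$, we have $\sum_ju_j^*g(k)zu_j=Gz+\sum_ju_j^*g(k)[z,u_j]$, and
consequently
\[
 \|\rho(g(k)z)\|\ge c\|\rho(z)\|-N\sum_j\|[z,u_j]\|.
\]
By centrality, there is an integer $k^+>k$ such that
\begin{equation}\label{product}
 \|\rho(g(k)z)\|\ge c\|\rho(z)\|-(c/2)^L
\end{equation}
for all $\rho$, whenever $z$ is a product of fewer than $L$ elements
$g(k')$ with $k'\ge k^+$.

For each $\nu\ge1$, choose successively $k_1\ge\nu$ and $k_{l+1}\ge k_l^+$
for $1\le l<L$, so large that
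\[
 \|[x_i(k_l),x_j(k_{l'})]\|<1/\nu,\qquad
 \|[x_i(k_l)^*,x_j(k_{l'})]\|<1/\nu
\]
for all $l<l'$ and all $i,j$. Downward induction on $l$ using
\eqref{product} gives $\|\rho(g(k_l)\cdots g(k_L))\|\ge(c/2)^{L-l+1}$.
In particular,
\begin{equation}\label{nonzero}
 \|\rho(g(k_1)\cdots g(k_L))\|\ge(c/2)^L
\end{equation}
for every nonzero $\rho$. Write $\mathbf x_\nu=(x_i(k_l))_{l,i}$ for the
family so obtained, and put $h_\nu=h(\mathbf x_\nu)$. The sequence
$(h_\nu)$ is central.

Set $b_\nu=a^{1/2}h_\nu a^{1/2}\in\Her(a)$. We claim that, for some $\nu$,
the positive and negative parts of $b_\nu$ are both full. Suppose not. Then
for each $\nu$ there is a nonzero representation $\rho_\nu$ in which
$b_\nu$ is positive or negative. After passing to a subsequence, we have
$\epsilon\rho_\nu(b_\nu)\ge0$ for a fixed sign $\epsilon$. Let $\mathbf x$
be the family represented by $(\rho_\nu(\mathbf x_\nu))_\nu$ in
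\[
 \prod_\nu\rho_\nu(B)\Big/\bigoplus_\nu\rho_\nu(B).
\]
It satisfies the hypotheses of Lemma~\ref{average}, the last one by
\eqref{nonzero}. On the other hand, write $\sum_jr_j^*ar_j=1$. Centrality
gives
\[
 \Bigl\|h_\nu-\sum_jr_j^*b_\nu r_j\Bigr\|\longrightarrow0.
\]
Since $h(\mathbf x)$ is represented by $(\rho_\nu(h_\nu))_\nu$, it follows
that $\epsilon h(\mathbf x)\ge0$. This contradicts Lemma~\ref{average} and
proves the claim.
\end{proof}

We can now assemble the proofs of the main theorems.

\begin{proof}[Proof of Theorem~\ref{mainA}]
If $C^*(\Z\wr\Z)$ had locally finite nuclear dimension, then by
Lemma~\ref{permanence} so would the algebra $PRP$ of Lemma~\ref{wreath}.
This is excluded by Proposition~\ref{toeplitz}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainB}]
(1) The algebra $A$ is nuclear, so it has no normalized $2$-quasitrace by
Haagerup's theorem \cite{Haagerup}. A unital $C^*$-algebra without such a
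quasitrace has a properly infinite matrix algebra; see \cite{BH,MR}. Thus
there are $r\ge1$ and $v\in M_{r,2r}(A)$ with $v^*v=1_{2r}$.

Let $a\in A_+$ be full, and take $B$, $b$ and $w$ from Lemma~\ref{perturb}.
The isometry $w$ shows that $2r[1]\le r[1]$ in $\Cu(B)$. Hence $B$ has no
nonzero finite-dimensional representation, and every finite multiple of
$[1]$ is at most $r[1]$. Put $n=\dn B$. By Proposition~\ref{split}, there
are pairwise orthogonal positive elements $b_0,\ldots,b_n\in\Her(b)$ that
are full in $B$. Choose $k$ with $r[1]\le k[b_j]$ for all $j$. Then
\[
 (k+1)\cdot2[1]\le r[1]\le k[b_j]\qquad(0\le j\le n).
\]
Theorem~\ref{robert}(1) gives $2[1]\le\sum_j[b_j]\le[b]$ in $\Cu(B)$.
Since $b\precsim a$ in $A$, we conclude that $1\oplus1\precsim a$.

(2) Suppose that $A$ is not stably finite. Then some $M_k(A)$ contains an
infinite projection $e$. The corner $A_0=eM_k(A)e$ is simple, unital and
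infinite, so it has no tracial state. By Lemma~\ref{permanence} and part
(1), we have $e\oplus e\precsim a$ for every nonzero $a\in(A_0)_+$. Thus
$A_0$ is purely infinite, and so is the Morita equivalent algebra $A$.

For the last assertion, R\o rdam \cite{Rordam} constructed a separable,
unital, simple, nuclear UCT algebra with an infinite projection and a
nonzero finite projection. Ma and Zheng \cite[Theorem~1]{MZ} constructed a
separable, unital, simple, nuclear UCT algebra which is not purely
infinite, although its stabilization has no nonzero finite projection. Both
algebras are neither stably finite nor purely infinite. By (2), neither has
locally finite nuclear dimension.
\end{proof}

\end{document}
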